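\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\im}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\m}{\mathbf m}
\newcommand{\bb}{\mathfrak b}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title{On the asymptotic stability with scattering of ground states of the pure power NLS on the line for $3<p<5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For all $p\in(3,5)$ outside a discrete set, we prove that an even perturbation of a ground state of the pure power NLS on the line, small in the scaling critical weighted $L^2$ space, evolves into a ground state plus a free wave. The data need not have finite energy, and the Fermi Golden Rule can occur at any order $n$. The required spectral and Fermi Golden Rule properties are proved, not assumed. The exponent of the weight cannot be lowered. For data in $H^1\cap L^{2,1}$ we obtain the exact law $t^{-1/(2n-2)}$ for the decay of the internal mode.
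\end{abstract}

\section{Introduction}

We study even solutions of the Nonlinear Schr\"odinger Equation (NLS)
\begin{equation}\label{nls}
\im\partial_tu+\partial_x^2u=-f(u),\qquad f(u)=|u|^{p-1}u,\qquad 3<p<5 .
\end{equation}
Each $u_0\in L^2(\R)$ generates a unique solution in $C(\R,L^2)\cap L^4_{loc}(\R,L^\infty)$, see \cite{Ts}. The mass $Q(u)=\frac12\int|u|^2$ is conserved, and for $H^1$ data so is the energy $E(u)=\int\frac12|u'|^2-\frac1{p+1}|u|^{p+1}$. The ground states $e^{\im\omega t}\phi_\omega$ are given by
\[
\phi_\omega(x)=\omega^{\frac1{p-1}}\phi(\sqrt\omega x),\qquad
\phi(x)=\big(\tfrac{p+1}2\big)^{\frac1{p-1}}\sech^{\frac2{p-1}}\big(\tfrac{p-1}2x\big),
\]
and are orbitally stable in $H^1$ \cite{CL}. By scaling we may perturb $\phi=\phi_1$. We have
\[
q(\omega):=Q(\phi_\omega)=\omega^{\alpha_c}q(1),\qquad \alpha_c:=\frac{5-p}{2(p-1)}\in\big(0,\tfrac12\big),
\]
and $\||x|^{\alpha_c}u\|_{L^2}$ is scale invariant. We write $\|u\|_{L^{2,\alpha}}=\|\lr x^\alpha u\|_{L^2}$, where $\lr x=\sqrt{1+x^2}$, and $\Sigma=H^1\cap L^{2,1}$.

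The linearization at $\phi$ is $\partial_t\eta=\mathcal L\eta:=\im(\partial_x^2-1+Df(\phi))\eta$. Equivalently, $\im\partial_t(\eta,\bar\eta)^\intercal=H(\eta,\bar\eta)^\intercal$ with
\[
H=\sigma_3(-\partial_x^2+1)-\frac{\phi^{p-1}}2\begin{pmatrix}p+1&p-1\\1-p&-1-p\end{pmatrix},\qquad\sigma_3=\operatorname{diag}(1,-1).
\]
The following facts from \cite{Chang,KS,W} are collected in \cite[Sections 1 and 2]{CM}.

\begin{proposition}\label{known}
On even functions, the spectrum of $H$ consists of the set $\R\setminus(-1,1)$, which contains no eigenvalue, the eigenvalue $0$ of algebraic multiplicity two, and two simple eigenvalues $\pm\lambda$ with $0<\lambda<1$. The function $\lambda(p)$ is analytic, $\lambda(3+)=1$ and $\lambda(5-)=0$.
\end{proposition}

We complete this description in Section \ref{sec:spec}.

\begin{proposition}\label{spec}
For every $p\in(3,5)$ we have $\lambda'(p)<0$ and $4\lambda^2\ge(5-p)(p-1)$, and $Hw=\pm w$ has no nonzero bounded solution.
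\end{proposition}

So there are numbers $3=p_1<p_2<\dots\to5$ with $\lambda(p_n)=1/n$ for $n\ge2$. For $p\in(p_{n-1},p_n)$ we have $(n-1)\lambda<1<n\lambda$, and the Fermi Golden Rule (FGR) is of order $n$. We then set
\[
k=\sqrt{n\lambda-1},\qquad\alpha_n=\frac1{2(n-1)}.
\]
Since $(p-1)^3\ge4(5-p)$, Proposition \ref{spec} gives $n-1<1/\lambda\le\frac{p-1}{5-p}$. Hence
\begin{equation}\label{key}
\alpha_c<\alpha_n\le\tfrac12 .
\end{equation}
The FGR constant $\gamma_n(p)$, defined in \eqref{gamma}, is the amplitude of the wave emitted by the internal mode at order $n$. Let
\[
\mathbf F=\bigcup_{n\ge2}\{p\in(p_{n-1},p_n):\gamma_n(p)\ne0\}.
\]

\begin{proposition}\label{generic}
The set $(3,5)\setminus\mathbf F$ has no accumulation point in $(3,5)$.
\end{proposition}

In our main result, $\Phi[\omega,z]=\phi_\omega+O(|z|)$ is the Refined Profile of Section \ref{sec:ref}, and $z\in\mathbb C$ is the amplitude of the internal mode.

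\begin{theorem}\label{main}
Let $p\in\mathbf F$. For any $\eps>0$ there is $\delta>0$ such that, if $u_0$ is even and $\|u_0-\phi\|_{L^{2,\alpha_c}}<\delta$, then $u=e^{\im\theta}\Phi[\omega,z]+v$ with $\theta,\omega,z$ continuous in $t\in\R$ and
\begin{gather}
\sup_t\big(|\omega-1|+|z|+\|v\|_{L^2}\big)\le C(p)\|u_0-\phi\|_{L^2},\label{m1}\\
\|v\|_{L^{p-1}(\R,L^\infty)}+\big\|\lr t^{\alpha_c}\big(|z|^n+\|v\|_{L^{2,-4}}\big)\big\|_{L^2(\R)}<\eps.\label{m2}
\end{gather}
As $t\to\pm\infty$ we have $z(t)\to0$ and $\omega(t)\to\omega_\pm>0$, and there are $u_\pm\in L^{2,\alpha_c}$ with
\begin{equation}\label{m3}
\big\|u(t)-e^{\im\theta(t)}\phi_{\omega_\pm}-e^{\im t\partial_x^2}u_\pm\big\|_{L^2}\to0 .
\end{equation}
If moreover $u_0\in H^1$, then \eqref{m3} holds in $H^1$.
\end{theorem}

\begin{theorem}[Optimality of the weight]\label{optimal}
Let $3<p<5$ and $0\le\alpha<\alpha_c$. There are even data, arbitrarily close to $\phi$ in $H^1\cap L^{2,\alpha}$, for which \eqref{m3} fails as $t\to+\infty$ for every choice of $\theta$, $\omega_+$ and $u_+\in L^2$.
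\end{theorem}

\begin{theorem}[Decay of the internal mode]\label{rate}
Let $p\in\mathbf F$, $\Gamma=4nk|\gamma_n|^2$ and $M\ge1$. There is $\delta>0$ such that, if $u_0$ is even and $\|u_0-\phi\|_\Sigma<\delta$, then $\omega(t)-\omega_+=O(t^{-2\alpha_n})$ as $t\to+\infty$, and
\[
\lim_{t\to+\infty}t^{\alpha_n}|z(t)|\quad\text{exists and equals }0\text{ or }\big((n-1)\Gamma\omega_+\big)^{-\alpha_n}.
\]
The limit is nonzero if $0<\|u_0-\phi\|_{L^2}\le M|z(0)|$.
\end{theorem}

\begin{remark}
We do not treat the exponents in $(3,5)\setminus\mathbf F$, which include the $p_n$, nor perturbations that are not even.
\end{remark}

The closest earlier result is Theorem 1.7 of Cuccagna and Maeda \cite{CM}, which follows \cite{CM1,Mar,Ria}. It gives convergence to a ground state locally in space for small even $H^1$ perturbations and $n=3,4$. It assumes $\lambda'<0$, the absence of a threshold resonance and $\gamma_n\neq0$. The last two conditions are shown there to be generic, the FGR only for $n=3$. Theorem \ref{main} describes the solution on the whole line, covers all orders $n$, and removes these assumptions outside a discrete set. The two classes of data are not nested, since we ask for a weight and for no derivative. Theorem \ref{optimal} shows that the stronger conclusion is false without the weight.

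Asymptotic stability in the sense of \eqref{m3} was known on the line for nonlinearities of high degree at the origin. Internal modes are allowed by Buslaev and Sulem \cite{BS} for degree at least $9$, and by Cuccagna \cite{Cu} for degree at least $5$, see also Mizumachi \cite{Miz}. For lower degree, Collot and Germain \cite{CG} assume that there is no internal mode, and Li and L\"uhrmann \cite{LL} treat the cubic NLS. Germain \cite{Ger} lists internal modes among the two main gaps in this theory. Chen et al.\ \cite{CDKP} recently proved scattering for a quartic Klein--Gordon equation with a second order FGR. Rates like the one in Theorem \ref{rate} appear in \cite{BS} for $n=2$, and in Gang and Sigal \cite{GS} in higher dimension with a potential.

We use no virial inequality. The radiation is estimated with fractional powers of $x+2\im t\partial_x$, as in the small data theory of Nakanishi and Ozawa \cite{NO}, which requires a weight $\alpha\ge\alpha_c$. The slow decay of $z$ lets us propagate only the weights $\alpha<\alpha_n$. Inequality \eqref{key} makes these two constraints compatible for every $n$. The Refined Profile is due to Cuccagna and Maeda \cite{CM2,CM}. The damping of the discrete spectrum and the comparison of phases in Section \ref{sec:lin} are in the spirit of Beceanu \cite{Bec}.

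\section{Linearization}\label{sec:lin}

Let $L_+=-\partial_x^2+1-p\phi^{p-1}$ and $L_-=-\partial_x^2+1-\phi^{p-1}$. Take a real eigenvector $(\xi_{(1,0)},\xi_{(0,1)})^\intercal$ of $H$ for $\lambda$, and set $\xi_\pm=\xi_{(1,0)}\pm\xi_{(0,1)}$. Then $L_\pm\xi_\pm=\lambda\xi_\mp$. Since $L_-\ge0$ with kernel spanned by $\phi$, we have $\int\phi\xi_+=0$ and we can normalize $\int\xi_+\xi_-=1$.

Let $\lr{u,v}=\Re\int u\bar v$. We denote by $P_d$ the discrete spectral projection, both for $H$ and for $\mathcal L$, and set $P_c=1-P_d$. For $\mathcal L$, the range of $P_d$ is the real span of $\im\phi$, $\partial_\omega\phi_\omega|_{\omega=1}$, $\xi_+$ and $\im\xi_-$. The range of $P_c$ is its orthogonal complement for the symplectic form $\lr{\im\cdot,\cdot}$.

\begin{notation}
We write $U(t)=e^{\im t\partial_x^2}$ and
\[
\|v\|=\|v\|_{L^2},\qquad|v|_\pm=\|v\|_{L^{2,\pm4}},\qquad\|v\|_{\alpha,t}=\|U(-t)v\|_{L^{2,\alpha}}.
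\]
We fix an odd real function $\chi$ with $\chi(+\infty)=1$ and $\widehat{\chi'}\in C_c^\infty$. We also fix a Fourier multiplier $P$ with even symbol in $C_c^\infty$, equal to $1$ on $[-1,1]$. The letter $a$ denotes a small positive decay rate. Implicit constants may depend on $p$ and on the exponents $\alpha,\beta$, but not on $\eps$, $\delta$ or the time interval.
\end{notation}

Let $T_yv(x)=e^{\im yx-\im y^2t}v(x-2yt)$, so that $T_y=U(t)e^{\im yx}U(-t)$. For $0<\alpha<1$,
\begin{equation}\label{gal}
\||x|^\alpha U(-t)v\|^2=|2t|^{2\alpha}\|e^{-\im x^2/4t}v\|_{\dot H^\alpha}^2=c_\alpha\int\frac{\|T_yv-v\|^2}{|y|^{1+2\alpha}}\,dy .
\end{equation}
For $0\le\alpha<\frac12$, the space $\dot H^\alpha$ embeds in $L^{2/(1-2\alpha)}$, and functions of bounded variation are multipliers on it. Therefore
\begin{equation}\label{c1}
|v|_-\lesssim\sup_{x_0}\|v\|_{L^2(x_0,x_0+1)}\lesssim\lr t^{-\alpha}\|v\|_{\alpha,t},\qquad\|\chi v\|_{\alpha,t}\lesssim\|v\|_{\alpha,t}.
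\end{equation}
For $0\le\alpha\le1$, using $T_yf(v)=f(T_yv)$ and $U(t)xU(-t)=x+2\im t\partial_x$, we get
\begin{equation}\label{c2}
\|f(v)\|_{\alpha,t}\lesssim\|v\|_{L^\infty}^{p-1}\|v\|_{\alpha,t},\qquad\|v\|_{\alpha,t}\lesssim\lr t^\alpha\|v\|_\Sigma .
\end{equation}

We use the following weights on $[t_0,\infty)$ and kernel:
\begin{equation}\label{rho}
\rho(t)=\Big(1+\frac{t-t_0}\tau\Big)^\beta,\quad\tau\ge1,\quad0\le\beta\le\tfrac23,\qquad K(t)=\lr t^{-5/4}1_{t\ge0}.
\end{equation}
For $g$ supported in $[t_0,\infty)$ we have, uniformly in $\tau$ and $t_0$,
\begin{equation}\label{conv}
\|\rho\,K*g\|_{L^2}\lesssim\min\big(\|\rho g\|_{L^2},\|\rho g\|_{L^1}\big).
\end{equation}
Indeed, for $t_0=0$ and $s\le t$ we have $\rho(t)/\rho(s)\le(\frac{1+t}{1+s})^{2/3}\le(1+t-s)^{2/3}$, which gives the $L^1$ bound. For the $L^2$ bound, Young's inequality handles $s>t/2$, and the region $s<t/2$ contributes $O(\lr t^{-7/12}\|\rho g\|_{L^2})$.

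By Propositions \ref{known} and \ref{spec}, $H$ has no embedded eigenvalue and no threshold resonance. So the estimate of Krieger and Schlag \cite{KS}, recorded in \cite[Section 2]{CM}, applies:
\begin{equation}\label{ks}
|e^{t\mathcal L}P_cw|_-\lesssim\lr t^{-3/2}|w|_+ .
\end{equation}
The same bound holds for $S(t)=e^{t\mathcal L}P_c+e^{-t}P_d$ when $t\ge0$. The generator of $S$ is $\im(\partial_x^2-1)+B$, where $B=\im Df(\phi)-(\mathcal L+1)P_d$ is real linear and $|Bw|_+\lesssim|w|_-$. For a real continuous function $\theta$, let $B_\theta=e^{\im\theta}Be^{-\im\theta}$, and let $S_\theta(t,s)$ be the propagator of $\partial_tv=\im\partial_x^2v+B_{\theta(t)}v$. The next two propositions are proved in Section \ref{sec:smooth}.

\begin{proposition}[Local decay]\label{local}
Suppose $|\theta(t)-\theta(s)-(t-s)|\lesssim\eps\lr{t-s}$ on an interval $I\subset[0,\infty)$, with $\eps$ small. Then, for even $w$, $s\le t$ in $I$ and $0\le\alpha<\frac12$,
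\begin{align}
|S_\theta(t,s)w-e^{\im\theta(t)}S(t-s)e^{-\im\theta(s)}w|_-&\lesssim\eps^{1/4}K(t-s)|w|_+,\label{l1}\\
\big\|\lr t^\alpha|S_\theta(t,s)w|_-\big\|_{L^2_t(I\cap[s,\infty))}&\lesssim\|w\|_{\alpha,s},\label{l2}\\
\big\|\lr t^{2/3}|S_\theta(t,s)w|_-\big\|_{L^2_t(I\cap[s,\infty))}&\lesssim\|w\|_{1,s}+\lr s\|w\|.\label{l3}
\end{align}
\end{proposition}

On a time interval $[0,T)$ we set $\mathcal N_0=\sup_t\|v\|$ and, for $\alpha_c\le\alpha<\frac12$,
\[
\mathcal N_\alpha=\sup_t\|v\|_{\alpha,t}+\|\lr t^{(\alpha-\alpha_c)/2}v\|_{L^{p-1}_tL^\infty_x}.
\]

\begin{proposition}[Global estimate]\label{global}
Let $\alpha=0$ or $\alpha_c\le\alpha<\frac12$. If $v,F,G$ are even and $\partial_tv=\im\partial_x^2v+F+G$ on $[0,T)$, then
\[
\mathcal N_\alpha\lesssim\|v(0)\|_{L^{2,\alpha}}+\big\|\lr t^\alpha(|F|_++|v|_-)\big\|_{L^2_t}+\int_0^T\|G\|_{\alpha,t}\,dt .
\]
If $T=\infty$ and the right hand side is finite, $U(-t)v(t)$ converges in $L^2$.
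\end{proposition}

\section{Refined profile}\label{sec:ref}

Let $p\in(p_{n-1},p_n)$. For $\m=(m_1,m_2)$ write $z^\m=z^{m_1}\bar z^{m_2}$, $|\m|=m_1+m_2$ and $\overline\m=(m_2,m_1)$. Although $f$ has few derivatives at $0$, the profile can be built to any order $n$, because we expand in the ratio to $\phi$.

\begin{lemma}\label{formal}
There are real even functions $\xi_\m$ and $R_\pm$, exponentially decaying with their derivatives, and real numbers $\lambda_i$, with the following property. Set
\[
\Phi[z]=\phi+\sum_{1\le|\m|\le n}z^\m\xi_\m,\qquad\mu=\lambda+\sum_{3\le2i+1\le n}\lambda_i|z|^{2i},\qquad R_n[z]=z^nR_++\bar z^nR_-.
\]
Then $P_d(\im R_n[z])=0$, and for small $z$
\begin{gather}
-\Phi''+\Phi-f(\Phi)-\mu(z\partial_z-\bar z\partial_{\bar z})\Phi=R_n[z]+\widetilde R[z],\label{prof}\\
|\widetilde R|+|\partial_x\widetilde R|+|z||D_z\widetilde R|\lesssim|z|^{n+1}e^{-a|x|}.\label{Rt}
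\end{gather}
\end{lemma}

\begin{proof}
Expand $f(\Phi)=\phi^p(\Phi/\phi)^{\frac{p+1}2}(\overline\Phi/\phi)^{\frac{p-1}2}$ as a formal series in $z,\bar z$. The coefficient of $z^\m$ is
\[
\tfrac12\phi^{p-1}\big((p+1)\xi_\m+(p-1)\xi_{\overline\m}\big)+G_\m .
\]
Here $\phi^{-p}G_\m$ is a real combination of products of at least two ratios $\xi_{\m'}/\phi$, with $\sum|\m'|=|\m|$. Let $j=m_1-m_2$. If $j=0$, the coefficient of $z^\m$ on the left of \eqref{prof} vanishes when $L_+\xi_\m=G_\m$, and $L_+$ is invertible on even functions. If $j>0$, the coefficients of $z^\m$ and $z^{\overline\m}$ vanish when
\[
(H-j\lambda)\binom{\xi_\m}{\xi_{\overline\m}}=\binom{G_\m}{-G_{\overline\m}}+j\sum_{1\le i\le m_2}\lambda_i\binom{\xi_{\m-(i,i)}}{\xi_{\overline\m-(i,i)}}.
\]
We proceed by induction on $|\m|\ge2$. For $2\le j<n$ the operator $H-j\lambda$ is invertible. For $j=1$, since $\int\xi_+\xi_-=1$, one real value of $\lambda_{m_2}$ makes the equation solvable. For $j=n$ the right hand side is $\mathbf G=(G_{(n,0)},-G_{(0,n)})^\intercal$. We then solve with $P_d\mathbf G$ in its place, inside the range of $P_d$. This leaves $(R_+,-R_-)^\intercal=-P_c\mathbf G$, so that $P_d(\im R_n)=0$.

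The same induction shows that $\xi_\m$ and its derivatives are $O(e^{-b|x|})$ for all $b<\sqrt{1-|j|\lambda}$ if $|j|<n$, and for all $b<\sqrt{1-\lambda}$ if $|j|=n$. In particular they are $O(\phi e^{|\m|\lambda|x|})$. Indeed, these bounds at lower order give $G_\m=O(e^{-(p-n\lambda)|x|})$ with $p-n\lambda>1$, and the differential equation then gives the decay of $\xi_\m$.

The terms of $\widetilde R$ that come from $\mu$ clearly satisfy \eqref{Rt}. It remains to bound $f(\Phi)$ minus its formal Taylor polynomial of degree $n$. Put $r=|z|e^{\lambda|x|}$, and note that $(n+1)\lambda<3<p$. For a small constant $c$, where $r\le c$ the series converges, and Cauchy's estimates give the bound
\[
\phi^pr^{n+1}\lesssim|z|^{n+1}e^{-(p-(n+1)\lambda)|x|}.
\]
Where $r>c$, the Taylor polynomial obeys the same bound. In that region $e^{-|x|}\lesssim|z|^{1/\lambda}$. So $\phi$ and all the $z^\m\xi_\m$, with their $x$ derivatives, are $O(|z|^{1/\lambda})$; for $|\m|=n$ this uses $n>1/\lambda$. They are also $O(e^{-a|x|})$. Hence $f(\Phi)$, $\partial_xf(\Phi)$ and $|z|D_zf(\Phi)$ are $O(|z|^{n+1}e^{-a|x|})$, for a smaller $a$.
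\end{proof}

By \eqref{ks} we can define
\[
\mathbf Y=(Y_+,Y_-)^\intercal=\im\int_0^\infty e^{-\im s(H-n\lambda)}P_c\mathbf G\,ds=(H-n\lambda-\im0)^{-1}P_c\mathbf G .
\]
This is the even outgoing solution of $(H-n\lambda)\mathbf Y=P_c\mathbf G$. We define $\gamma_n$ by
\begin{equation}\label{gamma}
\mathbf Y=(\gamma_ne^{\im k|x|},0)^\intercal+o(1)\quad\text{as }|x|\to\infty .
\end{equation}
This expansion can be differentiated. We have $(R_+,R_-)^\intercal=\mathbf Y''+V\mathbf Y$ with $V$ a real symmetric matrix, so
\begin{equation}\label{flux}
\Im\int(Y_+R_++Y_-R_-)=\Im\big[\mathbf Y\cdot\overline{\mathbf Y}{}'\big]_{-\infty}^{+\infty}=-2k|\gamma_n|^2 .
\end{equation}
In scalar notation,
\begin{equation}\label{Y}
Y[z]:=\int_0^\infty S(s)\big(-\im R_n[e^{\im\lambda s}z]\big)ds=z^nY_++\bar z^n\overline{Y_-}.
\end{equation}

Set $\Phi[\omega,z](x)=\omega^{\frac1{p-1}}\Phi[z](\sqrt\omega x)$, $\Theta=(\theta,\omega,z)\in\R^4$ and $\Psi(\Theta)=e^{\im\theta}\Phi[\omega,z]$. We write $\partial_j$ for the four derivatives in $\Theta$, and $\nabla E(u)=-u''-f(u)$.

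\begin{proposition}[Refined Profile]\label{refined}
For $|z|+|\omega-1|$ small there is a $C^1$ vector field $\widetilde\Theta=(\omega,0,-\im\omega\mu z)+O(|z|^{n+1})$ such that
\begin{equation}\label{res}
\nabla E(\Psi)=\im D\Psi\,\widetilde\Theta+R,\qquad\lr{R,\partial_j\Psi}=0\ \text{ for all }j.
\end{equation}
Moreover, with $R^\flat=e^{-\im\theta}R-R_n[z]$,
\begin{gather*}
|R|+|\partial_xR|+|\partial_\omega R|\lesssim|z|^ne^{-a|x|},\\
|R^\flat|+|z||D_zR^\flat|\lesssim(|z|+|\omega-1|)|z|^ne^{-a|x|}.
\end{gather*}
\end{proposition}

\begin{proof}
The matrix $\lr{\im\partial_i\Psi,\partial_j\Psi}$ is invertible, since $q'\ne0$ and $\int\xi_+\xi_-=1$. So \eqref{res} determines $\widetilde\Theta$. By symmetry we may take $\theta=0$ and $\omega=1$. The vector field $(1,0,-\im\mu z)$ leaves the residual \eqref{prof}. Since $P_d(\im R_n)=0$, the products of this residual with $\partial_j\Psi$ are $O(|z|^{n+1})$, with $z$ derivatives $O(|z|^n)$. The same bounds then hold for the correction to the vector field, and the claims follow from \eqref{Rt}.
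\end{proof}

\section{Modulation, continuation argument and proof of Theorem \ref{main}}\label{sec:mod}

By the implicit function theorem, as long as $u(t)$ is $L^2$ close to the circle $\{e^{\im\theta}\phi\}$ we can write
\[
u=\Psi(\Theta)+v,\qquad\lr{\im v,\partial_j\Psi}=0\ \text{ for all }j.
\]
The function $\Theta(t)$ is locally absolutely continuous, and $Q(u)=Q(\Psi)+Q(v)$. Put
\[
X=\dot\Theta-\widetilde\Theta,\qquad N=f(\Psi+v)-f(\Psi)-Df(\Psi)v,\qquad\zeta=|z|^n .
\]
Then
\begin{equation}\label{veq0}
\partial_tv=\im\partial_x^2v+\im Df(\Psi)v+\im N-\im R-D\Psi X .
\end{equation}
Differentiate the orthogonality conditions in $t$, and the first identity of \eqref{res} in $\Theta_j$. Combining the two gives
\begin{equation}\label{mod}
\lr{\im D\Psi X,\partial_j\Psi}=\lr{\im v,D\partial_j\Psi X}+\lr{v,\partial_jR}-\lr{N,\partial_j\Psi}.
\end{equation}
We work on intervals $I=[t_0,T]\subset[0,\infty)$ where, for a small $\eps$,
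\begin{equation}\label{boot}
\sup_I\big(|z|+|\omega-1|+|v|_-\big)\le\eps,\qquad\|v\|_{L^{p-1}(I,L^\infty)}\le\eps .
\end{equation}
We have no pointwise control of $\|v(t)\|_{L^\infty}$. So we define
\[
\bb(t)=\eps^{2-p}\|v(t)\|_{L^\infty}^{p-1}\,1_{\{\|v(t)\|_{L^\infty}>\eps\}},\qquad h=\bb\,|v|_-,
\]
and note that $\int_I\bb\le\eps$. We have $\int e^{-a|x|}|N|\lesssim(1+\bb)|v|_-^2$, so \eqref{mod} gives
\begin{equation}\label{X}
|X|\lesssim|z|^{n-1}|v|_-+(1+\bb)|v|_-^2\lesssim\eps(|v|_-+h).
\end{equation}
In particular $|\dot\theta-1|\lesssim\eps+\bb$, and Proposition \ref{local} applies on $I$.

\begin{lemma}\label{split}
Under \eqref{boot} we have
\begin{equation}\label{veq}
\partial_tv=\im\partial_x^2v+B_\theta v-\im e^{\im\theta}R_n[z]+F+G,
\end{equation}
where $G=\im f(v)$ when $\bb=0$ and, for $0\le\alpha<\frac12$,
\[
|F|_+\lesssim\eps(\zeta+|v|_-),\qquad\|G\|_{\alpha,t}\lesssim\big(\bb+\|v\|_{L^\infty}^{p-1}\big)\|v\|_{\alpha,t}.
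\]
\end{lemma}

\begin{proof}
The orthogonality conditions give $|P_de^{-\im\theta}v|_+\lesssim\eps|v|_-$. So $\im Df(\Psi)v-B_\theta v$ and $-\im e^{\im\theta}R^\flat$ can be put in $F$. When $\bb=0$ we also put $\im(N-f(v))-D\Psi X$ in $F$, using $|N-f(v)|\lesssim|\Psi||v|^2$, and we apply \eqref{c2} to $G=\im f(v)$.

When $\bb\ne0$ we set $G=\im N-D\Psi X$. Then $\bb\ge\eps$, so $|X|\lesssim h$, and $\|D\Psi X\|_{\alpha,t}\lesssim\bb\|v\|_{\alpha,t}$ by \eqref{c1} and \eqref{c2}. Also $\|v\|_{L^\infty}+\|v\|_{L^\infty}^{p-1}\lesssim\bb$. Since $f$ is $C^3$ and gauge covariant,
\[
|N|\lesssim\bb|v|,\qquad|T_yN-N|\lesssim\bb\big(|T_yv-v|+|T_y\Psi-\Psi||v|\big).
\]
By \eqref{c1}, $\|(T_y\Psi-\Psi)v\|\lesssim\min(1,|y|\lr t)\lr t^{-\alpha}\|v\|_{\alpha,t}$. Now \eqref{gal} gives the bound on $N$.
\end{proof}

Define the incoming wave
\[
v_{in}(t)=S_\theta(t,t_0)v(t_0)+\int_{t_0}^tS_\theta(t,s)G(s)\,ds .
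\]
For a weight \eqref{rho}, with all time norms taken on $I$, set
\begin{gather*}
\mathcal M=\|\rho z\|_{L^\infty}+\|\rho(\zeta+|v|_-)\|_{L^2},\qquad\mathcal I=\|\rho|v_{in}|_-\|_{L^2}+\|\rho h\|_{L^1},\\
\mathcal J^2=\beta\int_I\rho^2(\tau+t-t_0)^{-1-2\alpha_n}dt .
\end{gather*}
The following is proved in Section \ref{sec:fgr}.

\begin{proposition}[FGR estimate]\label{fgr}
Let $p\in\mathbf F$ and assume \eqref{boot}. Then
\begin{equation}\label{M}
\mathcal M\lesssim|z(t_0)|+\mathcal I+\mathcal J .
\end{equation}
There is a fixed function $y$ of $(\omega,z)$, with $y=(1+O(\eps))|z|^2$, such that
\begin{equation}\label{y}
\dot y=-\Gamma y^n+r,\qquad\|\rho^2r\|_{L^1}\lesssim\|\rho^2\zeta|v_{in}|_-\|_{L^1}+\eps^{1/4}(\mathcal M+\mathcal I)^2 .
\end{equation}
\end{proposition}

\begin{proposition}[Continuation]\label{cont}
Let $p\in\mathbf F$, $\alpha_c\le\alpha<\alpha_n$, $u_0\in L^{2,\alpha}$, and let $\delta_0=\|u_0-\phi\|>0$ be small. If \eqref{boot} holds on $[0,T]$ with $\eps$ small enough, then on $[0,T]$
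\begin{gather}
\mathcal N_0+\|z\|_{L^\infty}+\|\omega-1\|_{L^\infty}+\|\zeta+|v|_-\|_{L^2}\lesssim\delta_0,\label{ap0}\\
\mathcal N_\alpha+\|\lr t^\alpha z\|_{L^\infty}+\|\lr t^\alpha(\zeta+|v|_-)\|_{L^2}\lesssim\|u_0-\phi\|_{L^{2,\alpha}}+\delta_0^{1-\alpha/\alpha_n}.\label{ap1}
\end{gather}
\end{proposition}

\begin{proof}
All the norms are finite. Indeed $T_yu$ solves \eqref{nls}, so Gronwall's inequality for $T_yu-u$ and \eqref{gal} bound $\|u\|_{\alpha,t}$ on $[0,T]$.

Let $\sigma\in\{0,\alpha\}$, and let $\mathcal I_\sigma$ be $\mathcal I$ for the weight $(1+t)^\sigma$. By Lemma \ref{split}, $\int\|G\|_{\sigma,t}dt\lesssim\eps\mathcal N_\sigma$. Hence \eqref{l2}, \eqref{c1} and Proposition \ref{global} give
\begin{equation}\label{IN}
\begin{aligned}
\mathcal I_\sigma&\lesssim\|u_0-\phi\|_{L^{2,\sigma}}+\eps\mathcal N_\sigma,\\
\mathcal N_\sigma&\lesssim\|u_0-\phi\|_{L^{2,\sigma}}+\|\lr t^\sigma(\zeta+|v|_-)\|_{L^2}+\eps\mathcal N_\sigma .
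\end{aligned}
\end{equation}
Take first $\sigma=\beta=0$, so that $\mathcal J=0$. Then \eqref{M} and \eqref{IN} give \eqref{ap0}, the bound on $\omega$ following from $Q(u_0)=Q(\Psi)+Q(v)$.

Next take $\beta=\alpha$ and $\tau=\delta_0^{-1/\alpha_n}$. Since $\alpha<\alpha_n$, we have $\mathcal J\lesssim\tau^{-\alpha_n}=\delta_0$. Also $\lr t^\alpha\lesssim\tau^\alpha\rho\lesssim\tau^\alpha+\lr t^\alpha$. So \eqref{M} yields
\[
\tau^\alpha\mathcal M\lesssim\tau^\alpha(\delta_0+\mathcal I_0)+\mathcal I_\alpha\lesssim\delta_0^{1-\alpha/\alpha_n}+\|u_0-\phi\|_{L^{2,\alpha}}+\eps\mathcal N_\alpha .
\]
Together with \eqref{IN}, this is \eqref{ap1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By time reversal it is enough to consider $t\ge0$. By \eqref{key}, Proposition \ref{cont} applies with $\alpha=\alpha_c$. For $\delta$ small it improves \eqref{boot}. So the decomposition is global, \eqref{m1} and \eqref{m2} hold, and $z\to0$. By Proposition \ref{global}, $U(-t)v\to u_+$ in $L^2$, and $u_+\in L^{2,\alpha_c}$ by Fatou's lemma. Then $Q(\Psi)=Q(u_0)-Q(v)$ converges, and so does $\omega$. This proves \eqref{m3}.

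Let now $u_0\in H^1$. The conservation laws bound $v$ in $H^1$, so $|X|\lesssim|v|_-$. Differentiating \eqref{veq0}, we get $(\partial_t-\im\partial_x^2)v'=F_1+G_1$ with
\[
|F_1|\lesssim e^{-a|x|}(|v'|+|v|+\zeta+|v|_-),\qquad G_1=\im Df(v)v'\in L^1_tL^2_x .
\]
We use the smoothing estimates of \cite{KPV}:
\begin{equation}\label{kpv}
\||\partial_x|^{\frac12}U(t)g\|_{L^\infty_xL^2_t}\lesssim\|g\|,\qquad\Big\|\partial_x\int_0^tU(t-s)F\,ds\Big\|_{L^\infty_xL^2_t}\lesssim\|F\|_{L^1_xL^2_t}.
\end{equation}
Apply them to the frequencies above a large $\nu$, and bound the lower frequencies of $v'$ by $|v|_-$. This gives
\[
\||v'|_-\|_{L^2(0,T)}\le C(\nu,u_0)+C(u_0)\nu^{-1}\||v'|_-\|_{L^2(0,T)}.
\]
Thus $|F_1|_+\in L^2(0,\infty)$. By the dual of the first estimate in \eqref{kpv}, $U(-t)(1-P)v'$ converges in $L^2$. Hence $U(-t)v$ converges in $H^1$.
\end{proof}

\section{The Fermi Golden Rule: proof of Proposition \ref{fgr}}\label{sec:fgr}

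We first compare $v$ with the outgoing wave \eqref{Y}.

\begin{lemma}\label{out}
We have $|e^{-\im\theta}v-Y[z]|_-\le|v_{in}|_-+e$, where $\|\rho e\|_{L^2}\lesssim\eps^{1/4}(\mathcal M+\mathcal I)$.
\end{lemma}

\begin{proof}
Let $g=(\zeta+|v|_-+h)1_I$. Apply Duhamel's formula to \eqref{veq}, and use \eqref{l1}, \eqref{ks} and \eqref{Y}. The inequality then holds with
\[
e(t)\lesssim\eps^{1/4}K*g+\lr{t-t_0}^{-1/2}\zeta(t)+\int_{t_0}^t\lr{t-s}^{-3/2}\big|z^n(s)-e^{\im n\lambda(t-s)}z^n(t)\big|ds .
\]
By \eqref{X}, $|\frac d{dt}(e^{\im n\lambda t}z^n)|\lesssim\eps g$. So the part $t-s\le1/\eps$ of the integral is at most a constant times
\[
\eps\int_{0\le t-s\le1/\eps}\lr{t-s}^{-1/2}g(s)\,ds\lesssim\eps^{1/4}K*g .
\]
For $t-s>1/\eps$ we have $\lr{t-s}^{-3/2}\le\eps^{1/4}K(t-s)$, so that part is $O(\eps^{1/4}(K*g+\zeta))$. Finally, splitting at $t-t_0=\eps^{-1/2}$ and using $\zeta\le\eps|z|$,
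\[
\|\rho\lr{t-t_0}^{-1/2}\zeta\|_{L^2}\lesssim\eps^{1/4}\|\rho\zeta\|_{L^2}+\eps^{3/4}\|\rho z\|_{L^\infty}.
\]
We conclude by \eqref{conv}.
\end{proof}

Define $\hat\omega=\omega+O(|z|^2)$ by $q(\hat\omega)=Q(\Psi)$, and let $\mathcal A=E(\Psi)-E(\phi_{\hat\omega})$. This involves only the profile, so it is defined for solutions of infinite energy. Expanding $E+Q$ at $\phi$ and rescaling, we find $\mathcal A=\frac\lambda2|z|^2(1+O(\eps))$. By \eqref{res} and the gauge invariance of $E$,
\begin{equation}\label{EQ}
\tfrac d{dt}E(\Psi)=-\lr{\im D\Psi X,D\Psi\widetilde\Theta},\qquad\tfrac d{dt}Q(\Psi)=\lr{\im D\Psi X,\partial_\theta\Psi}.
\end{equation}
Since $\partial_\omega E(\phi_\omega)=-\omega q'(\omega)$, we get $\dot{\mathcal A}=-\lr{\im D\Psi X,D\Psi Z}$, where
\[
Z=\widetilde\Theta-(\hat\omega,0,0)=(0,0,-\im\lambda z)+O(\eps|z|).
\]
Contract \eqref{mod} with $Z$, and use Proposition \ref{refined} and \eqref{X}:
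\[
\dot{\mathcal A}=n\lambda\lr{e^{-\im\theta}v,\im(z^nR_+-\bar z^nR_-)}+O(\eps r_0),\qquad r_0=\zeta^2+|v|_-^2+|z|h .
\]
By \eqref{Y} and \eqref{flux}, there is a constant $c$ such that
\[
\lr{Y[z],\im(z^nR_+-\bar z^nR_-)}=-2k|\gamma_n|^2\zeta^2+\Re(cz^{2n}).
\]
Also $\frac d{dt}z^{2n}=-2\im n\lambda z^{2n}+O(\eps r_0)$. So for a suitable $c'$ the function $y=\frac2\lambda\mathcal A+\Re(c'z^{2n})$ satisfies
\[
\dot y=-\Gamma y^n+r,\qquad|r|\lesssim\zeta(|v_{in}|_-+e)+\eps r_0 .
\]
With Lemma \ref{out} this proves \eqref{y}.

Since $\Gamma>0$ and $\frac n{n-1}=1+2\alpha_n$, Young's inequality gives
\[
2\rho\dot\rho\,y\le\tfrac\Gamma2\rho^2y^n+C\beta\rho^2(\tau+t-t_0)^{-1-2\alpha_n}.
\]
Integrating $\frac d{dt}(\rho^2y)$, we obtain
\[
\|\rho z\|_{L^\infty}^2+\|\rho\zeta\|_{L^2}^2\lesssim|z(t_0)|^2+\mathcal J^2+\mathcal M\mathcal I+\eps^{1/4}(\mathcal M+\mathcal I)^2 .
\]
Lemma \ref{out} also gives $\|\rho|v|_-\|_{L^2}\lesssim\|\rho\zeta\|_{L^2}+\mathcal I+\eps^{1/4}\mathcal M$. These two inequalities imply \eqref{M}. \qed

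\section{Proof of Propositions \ref{local} and \ref{global}}\label{sec:smooth}

The free flow has a resonance at zero frequency, which odd functions do not see. We multiply the low frequencies by $\chi$ to make them odd.

\begin{lemma}\label{free}
Let $0\le\alpha<\frac12$. Suppose that each of $g$ and $F$ is odd in $x$ or has Fourier transform vanishing on $(-1,1)$. Then
\begin{gather}
\|\lr t^\alpha|U(t)g|_-\|_{L^2}\lesssim\|g\|_{L^{2,\alpha}},\qquad\|\lr t^{2/3}|U(t)g|_-\|_{L^2}\lesssim\|g\|_{L^{2,1}},\label{f1}\\
\Big\|\int U(-t)F(t)\,dt\Big\|_{L^{2,\alpha}}\lesssim\|\lr t^\alpha|F|_+\|_{L^2}.\label{f2}
\end{gather}
For $\alpha_c\le\alpha<\frac12$ and arbitrary $g$,
\begin{equation}\label{f3}
\|\lr t^{(\alpha-\alpha_c)/2}U(t)g\|_{L^{p-1}_tL^\infty_x}\lesssim\|g\|_{L^{2,\alpha}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta_\nu$, $\nu\in2^{\mathbb Z}$, be Littlewood--Paley projections, and let $c_\nu=\min(\nu^{1/2},\nu^{-1/2})$. The bounds below hold for all functions when $\nu\ge\frac12$, and for odd functions when $\nu<\frac12$. By \eqref{kpv}, applied to $\partial_xU(t)g$ in the odd case,
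\begin{equation}\label{dy}
\||U(t)\Delta_\nu g|_-\|_{L^2}\lesssim c_\nu\|\Delta_\nu g\|.
\end{equation}
Hardy's inequality for $\hat g$ gives
\[
\|\Delta_\nu g\|\lesssim\min(1,\nu)\|g\|_{L^{2,1}},\qquad\|x\partial_x^{-1}\Delta_\nu g\|\lesssim\nu^{-1}\|g\|_{L^{2,1}}.
\]
We have $2\im t\,U(t)\Delta_\nu g=(U(t)x-xU(t))\partial_x^{-1}\Delta_\nu g$. Using \eqref{dy} on the first term and \eqref{kpv} on the second,
\[
\|t|U(t)\Delta_\nu g|_-\|_{L^2}\lesssim c_\nu\nu^{-1}\|g\|_{L^{2,1}}.
\]
Interpolation with \eqref{dy} gives $c_\nu\nu^{-\alpha}\|g\|_{L^{2,\alpha}}$ for the weight $|t|^\alpha$, and $c_\nu\nu^{-2/3}\min(1,\nu)^{1/3}\|g\|_{L^{2,1}}$ for the weight $|t|^{2/3}$. Both are summable in $\nu$, which proves \eqref{f1}.

Let $W_\nu=\int U(-t)\Delta_\nu F\,dt$. By duality, $\|W_\nu\|\lesssim c_\nu\||F|_+\|_{L^2}$. Moreover
\[
xW_\nu=\int U(-t)\big(\Delta_\nu x+[x,\Delta_\nu]+2\im t\partial_x\Delta_\nu\big)F\,dt,
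\]
so $\|W_\nu\|_{L^{2,1}}\lesssim c_\nu(\nu+\nu^{-1})\|\lr t|F|_+\|_{L^2}$. By interpolation the constant for $L^{2,\alpha}$ is $c_\nu(\nu+\nu^{-1})^\alpha$, which is summable. This proves \eqref{f2}.

Finally, let $g_j$ be the restriction of $g$ to $\lr x\sim2^j$. On $\lr t\sim4^l$, the $L^4_tL^\infty_x$ Strichartz estimate and the $L^1\to L^\infty$ estimate give
\[
\|\lr t^{(\alpha-\alpha_c)/2}U(t)g_j\|_{L^{p-1}_tL^\infty_x}\lesssim2^{(l-j)\alpha}\min(1,2^{(j-l)/2})\,2^{j\alpha}\|g_j\|.
\]
As $0<\alpha<\frac12$ and $\ell^2\subset\ell^{p-1}$, Young's inequality for sequences gives \eqref{f3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Fix $s$ and let $\vartheta(t)=\theta(s)+t-s$, so that $S_\vartheta(t,s)=e^{\im\vartheta(t)}S(t-s)e^{-\im\theta(s)}$. We have $|e^{\im\theta(t)}-e^{\im\vartheta(t)}|\lesssim\eps^{1/4}\lr{t-s}^{1/4}$ and
\[
S_\theta(t,s)-S_\vartheta(t,s)=\int_s^tS_\theta(t,s')(B_\theta-B_\vartheta)(s')S_\vartheta(s',s)\,ds' .
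\]
On a compact subinterval of $I$, let $C_*<\infty$ be the best constant in $|S_\theta(t,s)w|_-\le C_*K(t-s)|w|_+$. By \eqref{ks} and $K*K\lesssim K$, the integral has norm $O(\eps^{1/4}C_*K(t-s))$ from $L^{2,4}$ to $L^{2,-4}$. Hence $C_*\lesssim1$, and \eqref{l1} follows.

Next let $w_1=U(t-s)(1-P)w$, $w_2=U(t-s)\chi Pw$ and $w_3=w_1+\chi w_2$. Then
\[
S_\theta(t,s)w=w_3+S_\theta(t,s)(1-\chi^2)Pw+\int_s^tS_\theta(t,s')\big(B_\theta w_3+\im[\partial_x^2,\chi]w_2\big)ds' .
\]
The function $w_2$ is odd and has Fourier support in a fixed compact set. So the source in the integral has $L^{2,4}$ norm $O(|w_1|_-+|w_2|_-)$. Also $|(1-\chi^2)Pw|_+\lesssim|w|_-$. Now \eqref{l2} follows from \eqref{f1}, \eqref{conv} and \eqref{c1}. For \eqref{l3} we argue in the same way, using $\|\chi Pw\|_{1,s}\lesssim\|w\|_{1,s}+s\|w\|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
Write $v=v_1+\chi v_2+v_3$ with
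\[
v_1=(1-P)v,\qquad v_2=\chi Pv,\qquad v_3=(1-\chi^2)Pv .
\]
The functions $v_1$ and $v_2$ solve the free equation with sources
\[
(1-P)F+(1-P)G\qquad\text{and}\qquad\big(\chi PF-\im[\partial_x^2,\chi]Pv\big)+\chi PG .
\]
In each case \eqref{f2} applies to the first term. We combine it with \eqref{f3} and with the Christ--Kiselev lemma \cite{CK}, which applies because $p-1>2$. For the terms with $G$ we use \eqref{c1}, \eqref{f3} and Minkowski's inequality. This bounds $v_1$ and $\chi v_2$.

For $v_3$ we have $\|v_3\|_\Sigma\lesssim|v|_-$ and $\|\partial_tv_3\|_\Sigma\lesssim|v|_-+|F|_++|G|_-$. By \eqref{c1}, $\lr t^\alpha\|v_3\|_\Sigma$ is then controlled in $L^2_t\cap L^\infty_t\subset L^{p-1}_t$, and \eqref{c2} completes the estimate.

If $T=\infty$, the same bounds show that $v_3\to0$, and that $U(-t)v_1$ and $U(-t)v_2$ converge in $L^2$. Finally $U(-t)\chi U(t)$ converges strongly to $\operatorname{sign}(-\im\partial_x)$.
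\end{proof}

\section{Proof of Proposition \ref{spec}}\label{sec:spec}

Let $\mathcal D=\phi\,\partial_x\phi^{-1}$, $b=\frac{p-1}2\in(1,2)$, $y=bx$ and $V=\sech^2y$. We use the factorization of \cite{Chang,Mar}, see \cite[Section 8]{CM}:
\begin{gather*}
\mathcal D^2L_+L_-=L_2L_3\mathcal D^2,\\
L_2=1-b^2\partial_y^2+(b-1)V,\qquad L_3=1-b^2\partial_y^2-(b-1)(2b-1)V .
\end{gather*}
The kernel of $\mathcal D^2$ is spanned by $\phi$ and $x\phi$, which $L_+L_-$ annihilates, and $(\mathcal D^*)^2$ is injective on $L^2$. So $\lambda^2$ is the only eigenvalue of $L_2L_3$ in $(0,1)$ on even functions.

We have $L_2\ge1$. The ground state $\sech^{(b-1)/b}y$ of $L_3$ has eigenvalue $b(2-b)>0$. The operator $L_2^{-1/2}L_3^{-1}L_2^{-1/2}$ is self-adjoint and positivity improving, with essential spectrum $[0,1]$. So its norm is $\lambda^{-2}$, and
\[
\lambda^2\ge b(2-b)=\tfrac14(5-p)(p-1);
\]
compare \cite[Theorem 3.8]{Chang}. By the Perron--Frobenius theorem there are $g,h>0$ with $L_3h=\lambda g$ and $L_2g=\lambda h$. Since
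\begin{equation}\label{hg}
(1+\lambda-b^2\partial_y^2)(h-g)=(b-1)V\big((2b-1)h+g\big),
\end{equation}
we have $h>g$. Now
\[
b\,\partial_bL_3=2(L_3-1)-(3b-2)V,\qquad b\,\partial_bL_2=2(L_2-1)+(2-b)V .
\]
With integrals in $y$, the Feynman--Hellmann formula gives
\[
2b\,\partial_b\lambda\int hg=\int\big(4\lambda hg-2h^2-2g^2\big)-\int V\big((3b-2)h^2-(2-b)g^2\big)<0 .
\]

For the last claim, consider the form
\[
\mathfrak q(h,g)=\int b^2(h'^2+g'^2)-(b-1)(2b-1)Vh^2+(b-1)Vg^2+(h-g)^2 .
\]
If $h(0)=0$ then $\int h'^2\ge2\int Vh^2$, because $\tanh y$ solves $-w''=2Vw$. So $\mathfrak q$ is positive definite on the hyperplane $h(0)=0$. On the eigenpair above, $\mathfrak q=2(\lambda-1)\int hg<0$.

Applying $\mathcal D^2$ to the difference of the components of a bounded solution of $Hw=\pm w$, we would get a nonzero bounded real pair with $L_3h_0=g_0$ and $L_2g_0=h_0$. By the sum and difference of these equations, $h_0'$, $g_0'$ and $h_0-g_0$ decay exponentially. So $(h_0,g_0)$ lies in the kernel of $\mathfrak q$. Then $\mathfrak q\le0$ on a two dimensional space, which meets the hyperplane nontrivially. This is a contradiction. \qed

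\section{The analyticity of $\gamma_n(p)$ and proof of Proposition \ref{generic}}

As in \cite[Section 8]{CM} we argue by analytic continuation, but we continue towards $p=5$ rather than $p=3$. Fix $n\ge2$, and let $\mathcal Z=z\partial_z$.

Put $(a_j,b_j)=(\xi_{(j,0)},\xi_{(0,j)})$ for $j<n$, and $(a_n,b_n)^\intercal=\mathbf Y+(\xi_{(n,0)},\xi_{(0,n)})^\intercal$. Modulo $z^{n+1}$, the series $\mathsf a=\phi+\sum a_jz^j$ and $\mathsf b=\phi+\sum b_jz^j$ solve
\begin{equation}\label{ab}
-\mathsf a''+\mathsf a-\lambda\mathcal Z\mathsf a=\mathsf a^{\frac{p+1}2}\mathsf b^{\frac{p-1}2},\qquad-\mathsf b''+\mathsf b+\lambda\mathcal Z\mathsf b=\mathsf a^{\frac{p-1}2}\mathsf b^{\frac{p+1}2}.
\end{equation}
Let $F_j$ be the coefficient of $z^j$ in the first right hand side. Let $\kappa_j=\sqrt{1-j\lambda}$, with $\kappa_n=-\im k$. Then
\begin{equation}\label{gF}
a_j=\frac{e^{-\kappa_j|\cdot|}}{2\kappa_j}*F_j,\qquad\gamma_n=\frac1{2\kappa_n}\int e^{\kappa_nx}F_n\,dx .
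\end{equation}
For $p\in(p_n,5)$ we define $\gamma_n$ by the same recursion and formula, with $\kappa_n>0$. Given $\lambda_*>\lambda$, let $\mathcal E_j$ be the Banach space of even continuous functions that are $O(e^{(j\lambda_*-1)|x|})$.

\begin{lemma}\label{mero}
Let $p_*\in[p_{n-1},5)$ with $p_*>3$. Near $p_*$, $\gamma_n$ is the restriction of a meromorphic function of $s$, where $p=p_*+s^2$ and $s\in\R_+\cup(-\im\R_+)$.
\end{lemma}

\begin{proof}
Since $\lambda'<0$, all the $\kappa_j$ are analytic in $s$ near $0$. When $p_*=p_n$, the two rays give the two branches of $\kappa_n$ chosen above. Take $\lambda_*>\lambda(p_*)$ with $p_*-n\lambda_*>1$, so that $\Re\kappa_j>1-j\lambda_*$ for $s$ near $0$.

The function $e^{|x|}\phi$ is analytic in $p$ with values in $L^\infty$, and is bounded away from zero. The eigenvector $(a_1,b_1)$ is analytic in $L^2$, and hence in $\mathcal E_1^2$ by its integral equation. For $2\le j\le n$ the integral form of \eqref{ab} reads
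\[
(1+\mathcal K_j(s))(a_j,b_j)^\intercal=g_j(s).
\]
By induction $g_j$ is meromorphic with values in $\mathcal E_j^2$. The operator $\mathcal K_j$ is compact on $\mathcal E_j^2$, and analytic except possibly for a pole at $s=0$ with residue of rank one.

For small $s>0$, the operator $1+\mathcal K_j$ is injective. Indeed, an element of its kernel is a decaying or outgoing solution of $Hw=j\lambda w$. An outgoing solution decays by the computation in \eqref{flux}, and $j\lambda$ is not an eigenvalue. The meromorphic Fredholm theorem completes the induction, and \eqref{gF} gives the claim.
\end{proof}

\begin{lemma}\label{five}
We have $\gamma_n(p)\ne0$ for $p$ close to $5$.
\end{lemma}

\begin{proof}
Take $\lambda_*=\frac1{2n}$ and let $p\to5$, so that $\lambda\to0$. Write $\mathsf a=\psi e^\sigma$ and $\mathsf b=\psi e^{-\sigma}$ as formal series modulo $z^{n+1}$. Then \eqref{ab} becomes
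\[
-\psi''+(1-\lambda\mathcal Z\sigma-\sigma'^2)\psi=\psi^p,\qquad(\psi^2\sigma')'=-\lambda\psi\mathcal Z\psi .
\]
Integrating the second equation, we get $\int\psi^2=\int\phi^2$ and
\[
\sigma=\sigma_0+\lambda T,\qquad\sigma_0=\sigma|_{x=0},\qquad T(x)=\int_0^{|x|}\psi^{-2}(x')\int_{x'}^\infty\psi\mathcal Z\psi\ dx' .
\]
Define series $\omega=1-\lambda\mathcal Z\sigma_0$ and $W$ by $\psi=\phi_\omega+\lambda^2W$. Then
\begin{gather*}
-W''+\omega W-\lambda^{-2}(\psi^p-\phi_\omega^p)=(\mathcal ZT+T'^2)\psi,\\
\lambda^{-2}(q(\omega)-q(1))+\int\phi_\omega W+\frac{\lambda^2}2\int W^2=0 .
\end{gather*}
Let $\Lambda=\partial_\omega\phi_\omega|_{\omega=1}$ and $\mathcal Tg(x)=\int_0^{|x|}\phi^{-2}(x')\int_{x'}^\infty\phi g\,dx'$. The coefficients of $z^j$ satisfy
\begin{equation}\label{Wj}
L_+W_j=j^2\phi\,\mathcal T(\omega_j\Lambda+\lambda^2W_j)+\ell_j,\qquad\frac{q'(1)}{\lambda^2}\,\omega_j+\int\phi W_j=\ell_j',
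\end{equation}
where $\ell_j,\ell_j'$ depend only on the lower coefficients and vanish for $j=1$. The operators $\phi\mathcal T$, $\phi\,\partial_x\mathcal T$ and $L_+^{-1}$ are bounded for the norm of $\mathcal E_j$, uniformly in $p$. The derivatives of $q$ at $1$ are $O(q'(1))$. So if $\omega_i$ and $\|W_i\|_{\mathcal E_i}$ are bounded for $i<j$, then $\|\ell_j\|_{\mathcal E_j}\lesssim1$ and $|\ell_j'|\lesssim1+q'(1)/\lambda^2$.

The first equation in \eqref{Wj} gives, in $\mathcal E_j$,
\[
W_j=j^2\omega_j\big(W_*+O(\lambda^2)\big)+O(\|\ell_j\|_{\mathcal E_j}),\qquad W_*=L_+^{-1}(\phi\mathcal T\Lambda).
\]
At $p=5$ we have $\phi\Lambda=\frac14(x\phi^2)'$, so $\mathcal T\Lambda=-x^2/8$. Since $L_+\Lambda=-\phi$,
\[
\int\phi W_*=-\int\phi\Lambda\,\mathcal T\Lambda\longrightarrow-c_0,\qquad c_0=\frac1{16}\int x^2\phi^2\Big|_{p=5}>0 .
\]
For $j=1$ we must have $\omega_1\ne0$, since otherwise $a_1=b_1=0$. So \eqref{Wj} forces $q'(1)/\lambda^2\to c_0$.

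Multiplying $z$ by a nonzero constant does not affect the claim, so we may assume $\omega_1=-1$. For $j\ge2$, \eqref{Wj} now gives $(c_0(1-j^2)+o(1))\omega_j=O(1)$. By induction, all the $\omega_j$ and $W_j$ are bounded.

We have $\sigma_0=-\lambda^{-1}\sum\omega_jz^j/j$. In the variable $\tilde z=z/\lambda$, therefore, $\sigma=\tilde z+O(\lambda)$ and $\psi=\phi+O(\lambda)$, coefficient by coefficient. The first right hand side of \eqref{ab} is $\psi^pe^\sigma$, so
\[
\lambda^nF_n=\phi^p\big(1/n!+O(\lambda e^{|x|/2})\big).
\]
By \eqref{gF}, $\lambda^n\gamma_n$ tends to $\frac1{2\,n!}\int e^x\phi^5\,dx>0$.
\end{proof}

By Lemmas \ref{mero} and \ref{five} and connectedness, the zeros of $\gamma_n$ have no accumulation point in $[p_{n-1},5)\cap(3,5)$. Since $p_n\to5$, this proves Proposition \ref{generic}. \qed

\section{Proof of Theorem \ref{rate}}

By \eqref{key} we can fix $\alpha_c<\alpha<\alpha_n<\beta<\frac23$ with
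\[
\varsigma:=\frac{\beta-\alpha}{2/3-\alpha}\le\frac{(p-1)(\alpha-\alpha_c)}2 .
\]
For $\delta$ small, \eqref{ap0} and \eqref{ap1} hold on $[0,\infty)$. The solution is bounded in $H^1$, so $\|v\|_{L^\infty}\le\eps$ and $\bb=0$. Also $\|xu\|\lesssim\lr t$, whence $\|v\|_{1,t}\lesssim\lr t$. Interpolating between \eqref{l2} and \eqref{l3} and using \eqref{c2}, we get
\begin{equation}\label{inc}
\|\lr t^\beta|v_{in}|_-\|_{L^2(t_0,\infty)}\lesssim\lr{t_0}+\int_{t_0}^\infty\lr s^\varsigma\|v\|_{L^\infty}^{p-1}ds\lesssim\lr{t_0}.
\end{equation}

\emph{Existence of the limit.} Rescale the solution so that $\omega_+=1$. Scattering in $H^1$ gives $\|v\|_{L^\infty}\to0$. So for any $\eps>0$, \eqref{boot} holds on $[t_0,\infty)$ with $\bb=0$ once $t_0$ is large. Take $\tau=t_0$ and $I=[t_0,T]$. As $T\to\infty$, $\mathcal I$ stays bounded by \eqref{inc}, while $\mathcal J\approx t_0^{-\beta}T^{\beta-\alpha_n}\to\infty$. Since $\eps$ is arbitrary, Proposition \ref{fgr} yields
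\begin{equation}\label{block}
y(T)+\int_{T/2}^T(\zeta^2+|v|_-^2)\lesssim T^{-2\alpha_n},\qquad\int_{T/2}^T|r|=o(T^{-2\alpha_n}).
\end{equation}
So $w=t^{2\alpha_n}y$ is bounded and nonnegative, and in the variable $s=\log t$ it satisfies
\begin{equation}\label{w}
\frac{dw}{ds}=2\alpha_nw-\Gamma w^n+\tilde r,
\end{equation}
with $\int_s^{s+1}|\tilde r|\to0$. For $\tilde r=0$, the equilibrium $w_*=((n-1)\Gamma)^{-2\alpha_n}$ attracts compact subsets of $(0,\infty)$ uniformly. Hence $w\to0$ or $w\to w_*$. Undoing the scaling gives the stated values.

By \eqref{EQ} and \eqref{mod}, $|\frac d{dt}Q(\Psi)|\lesssim\zeta^2+|v|_-^2$. Since $Q(\Psi)=q(\omega)+O(|z|^2)$, \eqref{block} gives the rate for $\omega$.

\emph{The limit is nonzero.} Return to the original scaling, and suppose $0<\|u_0-\phi\|\le Mz_0$, where $z_0=|z(0)|$. Take $t_0=0$ and $\tau=z_0^{-1/\alpha_n}$. We have $\rho\lesssim1+\tau^{-\beta}\lr t^\beta$, so \eqref{IN} and \eqref{inc} give $\mathcal I\lesssim Mz_0$. By \eqref{M}, on $[0,T]$,
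\[
\mathcal M+\mathcal I\lesssim Mz_0(1+T/\tau)^{\beta-\alpha_n}.
\]
Fix $c$ with $\alpha_n/\beta<c<1$, and split the time integral at $\tau^c$. By \eqref{ap0} and \eqref{inc},
\[
\|\rho^2\zeta|v_{in}|_-\|_{L^1}\lesssim(Mz_0)^{n+1}\tau^{c/2}+\mathcal M\tau^{-c\beta}.
\]
Here $z_0^{n-1}\tau^{c/2}=\tau^{(c-1)/2}$ and $\tau^{-c\beta}/z_0=\tau^{\alpha_n-c\beta}$ both tend to $0$ with $\delta$.

Now $w=(\tau+t)^{2\alpha_n}y$ solves \eqref{w} in the variable $s=\log(\tau+t)$, with initial value $1+O(\eps)$. By \eqref{y},
\[
\sup_s\int_s^{s+1}|\tilde r|\le CM^2\eps^{1/4}+o(1)\quad\text{as }\delta\to0 .
\]
If we choose $\eps$ and then $\delta$ small, $w$ stays bounded away from $0$. \qed

\section{Proof of Theorem \ref{optimal}}

We add two wide solitons moving away from the origin. The construction is the one for solitons with large relative speed \cite{LLT}, with constants uniform in the width. For small $\kappa>0$ let
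\[
\psi_\pm=e^{\im(\pm x-2t+\kappa^2t)}\phi_{\kappa^2}(x\mp2t),\qquad W=\phi+\psi_++\psi_-,\qquad t_0=\kappa^{-1}\log^2\kappa .
\]
The functions $e^{\im t}\psi_\pm$ solve \eqref{nls}. So $e^{\im t}(W+\eta)$ solves \eqref{nls} for $t\ge t_0$ if
\begin{gather}
\eta(t)=-\int_t^\infty e^{(t-s)\mathcal L}\mathcal G(\eta)(s)\,ds,\label{fix}\\
\mathcal G(\eta)=\im\big(f(W+\eta)-f(\phi)-Df(\phi)\eta-f(\psi_+)-f(\psi_-)\big).\nonumber
\end{gather}
Let $\|g\|_*=\|g\|_{H^1}+\kappa\|xg\|$. By Weinstein \cite{W}, $e^{t\mathcal L}$ is bounded in $H^1$ on the symplectic complement of the generalized kernel, on which it grows linearly. Also $|\frac d{dt}\|xe^{t\mathcal L}g\||\lesssim\|e^{t\mathcal L}g\|_{H^1}$. Hence, for even $g$,
\[
\|e^{t\mathcal L}g\|_*\lesssim\lr{\kappa t}\big(\|g\|_*+|t|\,\|e^{-|x|/2}g\|\big).
\]
For $t\ge t_0$ we have $\|\mathcal G(0)\|_*\lesssim e^{-2\kappa t}$. If $\|\eta_1\|_*,\|\eta_2\|_*\le e^{-\kappa t}$, then
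\begin{align*}
\|\mathcal G(\eta_1)-\mathcal G(\eta_2)\|_*&\lesssim(\kappa^2+e^{-\kappa t})\|\eta_1-\eta_2\|_*,\\
\|e^{-|x|/2}(\mathcal G(\eta_1)-\mathcal G(\eta_2))\|&\lesssim e^{-\kappa t}\|\eta_1-\eta_2\|_* .
\end{align*}
These follow from $|\psi_\pm|^{p-1}\lesssim\kappa^2$ and $|\psi_\pm|+|\psi_\pm'|\lesssim\kappa^{\frac2{p-1}}e^{-\kappa|x\mp2t|}$.

Consider the unit ball of even functions for the norm $\sup_{t\ge t_0}e^{\kappa t}\|\eta\|_*$. There the right hand side of \eqref{fix} has Lipschitz constant $O(\kappa+\kappa^{-2}e^{-\kappa t_0})$, and its value at $0$ has norm $O(\kappa^{-2}e^{-\kappa t_0})$. So for small $\kappa$ it has a fixed point $\eta$.

Let $u_0=(W+\eta)(t_0)$. Since $\alpha<\alpha_c$,
\[
\|u_0-\phi\|_{H^1\cap L^{2,\alpha}}\lesssim\kappa^{\alpha_c}t_0^\alpha+\kappa^{-1}e^{-\kappa t_0}\to0\quad\text{as }\kappa\to0 .
\]
The solution with datum $u_0$ is $e^{\im t}(W+\eta)(t+t_0)$. Its $L^2$ norm on the unit interval centred at $2(t+t_0)$ has a positive limit. The norms of $\phi_{\omega_+}$ and of $U(t)u_+$ on this interval tend to $0$. So \eqref{m3} fails. \qed

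\end{document}
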